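\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Ovals inequality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed hypersurface of $\R^{n+1}$ with the same volume as the unit sphere $S^n$, and let $A$ be its second fundamental form. We prove for every $n\ge2$ that the lowest eigenvalue of $-\Delta+|A|^2$ is at least $n$, with equality only for the round sphere. Nothing is assumed about topology or convexity. For $n=1$ the inequality is the Ovals Conjecture of Benguria and Loss, recently proved by Suragan. We also show, in arbitrary codimension, that the sphere minimizes the lowest eigenvalue of $-\Delta+\alpha|H|^2$ for $0<\alpha\le\frac14$. No larger coupling constant works in all dimensions.
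\end{abstract}

%==========================================
\section{Introduction}
%==========================================

Let $M$ be a closed hypersurface of $\R^{n+1}$ with second fundamental form $A$, so that $|A|^2$ is the sum of the squared principal curvatures. We study the lowest eigenvalue $\lambda_M$ of the Schr\"odinger operator
\begin{equation}\label{eq:op}
-\Delta+|A|^2\quad\text{in}\quad L^2(M)
\end{equation}
and ask which shape of given volume makes it smallest.

For curves the question goes back to Exner, Harrell and Loss \cite{EHL}. Benguria and Loss \cite{BL} linked it to the Lieb--Thirring inequality and formulated the Ovals Conjecture: $\lambda_M\ge1$ if the length is $2\pi$. Burchard and Thomas \cite{BT} proved a local version, and Denzler \cite{De} showed that minimizers exist and are planar and convex. Linde obtained the lower bounds $0.608$ and $0.81$ \cite{Li06,Li25}, and Suragan reached $0.96$ \cite{Su1} before proving the conjecture \cite{Su2}; a solution had also been announced in \cite{Ch}. The one-dimensional Lieb--Thirring conjecture has been settled as well \cite{RS,OA}.

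In higher dimensions, sharp eigenvalue bounds have long been known for attractive curvature potentials \cite{Ha,HL,ES}. These are upper bounds and come from trial functions. For the repulsive potential in (\ref{eq:op}) one needs a lower bound, and no reduction to convex shapes or to an ordinary differential equation is known. The closest result is the sharp $L^2$ Michael--Simon inequality of Case and Mengesha \cite{CM}. Combined with H\"older's inequality, it shows that the sphere minimizes the lowest eigenvalue of $-\Delta+\alpha|H|^2$ for $0<\alpha\le\frac{n-2}{4n}$, where $H$ is the trace of $A$. Since $|A|^2\ge|H|^2/n$, this gives the sharp bound on $\lambda_M$ for $n\ge6$. For surfaces of genus zero, B\"ar's estimate for the Dirac operator \cite{Ba} gives half of the expected value; compare \cite{Fr}.

This article proves the sharp bound in all dimensions $n\ge2$, and in particular for closed surfaces of any genus in $\R^3$.

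%==========================================
\section{Result statement}
%==========================================

All manifolds are smooth, and `closed' means compact without boundary. A hypersurface is two-sided if it has a global unit normal $\nu$. Every closed embedded hypersurface is two-sided.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $M$ be a closed, two-sided, immersed hypersurface of $\R^{n+1}$. Then
\begin{equation}\label{eq:main}
\lambda_M\ge n\left(\frac{|S^n|}{|M|}\right)^{2/n},
\end{equation}
with equality if and only if $M$ is a round sphere.
\end{theorem}

Together with \cite{Su2}, this establishes (\ref{eq:main}) for every $n\ge1$. It also shows that the family of non-circular minimizers found by Benguria and Loss has no counterpart for $n\ge2$. For surfaces the theorem reads
\[
\int_M\left(|\nabla\psi|^2+(\kappa_1^2+\kappa_2^2)\psi^2\right)\ge\frac{8\pi}{|M|}\int_M\psi^2\qquad\text{for all }\psi\in H^1(M).
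\]
As for curves, it is essential that $M$ closes up. A flat disc with Dirichlet conditions gives only $\pi j_0^2\approx18.2$ in place of $8\pi\approx25.1$. Here $j_\mu$ is the first positive zero of the Bessel function $J_\mu$.

The second result is one ingredient of the proof. It holds in any codimension.

\begin{theorem}\label{thm:H}
Let $n\ge2$ and let $M$ be a closed, connected, immersed $n$-dimensional submanifold of $\R^{n+k}$ with mean curvature vector $H$. For all smooth positive functions $u$ and $F$,
\begin{equation}\label{eq:weighted}
\int_M\frac{4|\nabla u|^2+|H|^2u^2}{F}\ge n^2\left(\frac{|S^n|}{\int_MF^n}\right)^{2/n}\int_MFu^2,
\end{equation}
and equality is possible only if $M$ is a round sphere. In particular, for $0<\alpha\le\frac14$,
\begin{equation}\label{eq:alpha}
\inf\operatorname{spec}(-\Delta+\alpha|H|^2)\ge\alpha n^2\left(\frac{|S^n|}{|M|}\right)^{2/n},
\end{equation}
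with equality if and only if $M$ is a round sphere.
\end{theorem}

The stadium example of \cite{EHL} limits the coupling constants in both theorems. Join two nearby parallel flat $n$-balls along a thin rim, and use the Dirichlet ground state of one ball as a trial function. It does not feel the curvature. In the limit, its energy multiplied by $|M|^{2/n}$ is $j_{n/2-1}^2(2|B^n|)^{2/n}$, which is asymptotic to $\frac14n^2|S^n|^{2/n}$ as $n\to\infty$. So for each $\alpha>\frac14$ the bound (\ref{eq:alpha}) fails in high dimensions. Likewise, for $n=2$ the sphere is not the minimizer for $-\Delta+\alpha|A|^2$ once $\alpha>j_0^2/4\approx1.446$.

For $n\ge4$ one may take $\alpha=1/n$ in (\ref{eq:alpha}), and Theorem \ref{thm:main} follows in a stronger form. Most of the work concerns $n=2$ and $n=3$. In these two dimensions we do not know whether $|A|^2$ can be replaced by $|H|^2/n$, or whether higher codimension can be allowed.

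Section \ref{sec:prelim} fixes the notation and proves three short lemmas. Section \ref{sec:proof} contains the main argument for Theorem \ref{thm:main}, and Section \ref{sec:proofH} proves Theorem \ref{thm:H}. The key lemma used in Section \ref{sec:proof} has a longer proof, which is given in Section \ref{sec:hemi}.

%==========================================
\section{Preliminaries}\label{sec:prelim}
%==========================================

\subsection{Notation and closure condition}

Except in Section \ref{sec:proofH}, let $n\in\{2,3\}$ and $N:=n-1$. The eigenvalue $\lambda_M$ is attained on one component of $M$, and discarding the other components increases the right side of (\ref{eq:main}). We may therefore assume that $M$ is connected and, after a dilation, that $|M|=|S^n|$. Mean values over $M$ are written $\av{\cdot}$.

Stokes' theorem gives the \emph{closure condition}
\begin{equation}\label{eq:closure}
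\av{\nu}=0.
\end{equation}
For a direction $\omega\in S^n$ put
\[
c:=\nu\cdot\omega,\qquad M_\omega:=\{c>0\},\qquad a_\omega:=\frac{2|M_\omega|}{|M|}-1.
\]
We call $a_\omega$ the \emph{imbalance} of $M$ in the direction $\omega$. The function $c$ has mean zero and does not vanish identically, so $-1<a_\omega<1$.

\subsection{The shadow view}

The orthogonal projection $M_\omega\to\omega^\perp$ is a local diffeomorphism. It pulls the Euclidean metric back to a flat metric on $M_\omega$, whose volume element is $c$ times that of $M$. In this metric the gradient of a function $u$ has length $\|\nabla u\|_\omega/c$, where
\[
\|X\|_\omega^2:=c^2|X|^2+(X\cdot\omega)^2\le|X|^2\qquad\text{for tangent vectors }X.
\]
Let $\sigma$ be the volume measure of $M$ divided by $|S^{n-1}|$.

\begin{lemma}\label{lem:iso}
Let $u$ be smooth and positive on $M_\omega$ and tend to zero at its boundary. For every Borel function $\chi\ge0$,
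\[
\int_{M_\omega}\chi(u)\|\nabla u\|_\omega\dd\sigma\ge\int_0^\infty\chi(s)\Big(n\int_{\{u>s\}}c\dd\sigma\Big)^{N/n}\dd s.
\]
\end{lemma}

\begin{proof}
For almost every $s>0$ the set $\Sigma=\{u\ge s\}$ is compact with smooth boundary. Let $f(y)$ be the number of points of $\Sigma$ over $y\in\omega^\perp$. By the divergence theorem, the total variation of $f$ is at most the area of $\partial\Sigma$ in the flat metric. Since $f$ takes integer values, $f^{n/N}\ge f$. The sharp Sobolev inequality for functions of bounded variation therefore gives $|\partial\Sigma|\ge n|B^n|^{1/n}|\Sigma|^{N/n}$ in the flat metric. Apply the coarea formula and use $|S^{n-1}|=n|B^n|$.
\end{proof}

\subsection{Functions on the round hemisphere}

For $c\in[0,1]$ write
\[
r:=\sqrt{1-c^2},\qquad \mathrm dm:=r^{n-2}\dd c,\qquad m_0:=\int_0^1\mathrm dm.
\]
If $M$ is the unit sphere, then $m$ is the distribution of $c$ on $M_\omega$ under $\sigma$, and the Laplacian acts on functions of $c$ by
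\[
\Delta_0U=r^2U''-ncU'=r^{2-n}(r^nU')'.
\]

\begin{lemma}\label{lem:barta}
If $U\in C^1[0,1]$ and $U(0)=0$, then
\[
\int_0^1(1+Nc^2)U^2\dd m\le\frac9{11}\int_0^1r^2U'^2\dd m.
\]
\end{lemma}

\begin{proof}
For $\phi=c+c^3/8$ we have
\[
-\Delta_0\phi/c=n-\tfrac34+\tfrac38(n+2)c^2\ge\tfrac{11}9(1+Nc^2)(1+c^2/8),
\]
because the inequality holds at $c=0$ and $c=1$ and the right side is convex in $c^2$. Now integrate $U'^2\ge\phi'\,(U^2/\phi)'$ against $r^n\dd c$, and integrate by parts on the right.
\end{proof}

\subsection{Averaging the imbalance}

Put $q=\frac{11}4$ if $n=2$ and $q=3$ if $n=3$, and define $C_q$ by $C_q\int_0^1c^q\dd m=m_0$. At a point of $M$ with normal $\nu$, let $\bar a$ be the average of $a_\omega$ with respect to the probability density on $S^n$ proportional to $(\nu\cdot\omega)_+^q$. The next lemma extracts what we need from the closure condition.

\begin{lemma}\label{lem:kernel}
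Let $K_2=\frac7{38}$ and $K_3=\frac14$. For every continuous function $f$ on $M$,
\[
\av{f\bar a}\le\tfrac14K_n\av{|f-1|}^2.
\]
\end{lemma}

\begin{proof}
Let $\nu'$ be a second unit vector. Polar coordinates in a plane containing $\nu$ and $\nu'$ show that the average of $\operatorname{sgn}(\nu'\cdot\omega)$ with respect to the above density is $k(\nu\cdot\nu')$, where
\[
k(t)=\int_0^t(1-s^2)^{(q-1)/2}\dd s\Big/\int_0^1(1-s^2)^{(q-1)/2}\dd s.
\]
Thus $\bar a$ is the mean of $k(\nu\cdot\nu')$ as $\nu'$ runs over the normals of $M$.

Since $1<q\le3$, all Taylor coefficients of $k$ except the linear one are nonpositive. The kernels $(\nu\cdot\nu')^j$ are positive semidefinite on $S^n$, and $\nu\cdot\nu'$ acts only on spherical harmonics of degree one. Hence $K(t):=k_1t-k(t)$ defines a positive semidefinite kernel, if $k_1$ is chosen so that it annihilates the harmonics of degree one. This choice is
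\[
k_1=\frac{n+1}{m_0}\int_0^1c\,k(c)\dd m=\frac{n+1}{nm_0}\int_0^1k'(c)\,r^n\dd c .
\]
It equals $\frac32\cdot\frac{q+1}{q+2}=\frac{45}{38}$ for $n=2$ and $\frac54$ for $n=3$. So $|K|\le K(1)=K_n$.

Let $\mathcal K$ be the bilinear form with kernel $K(\nu\cdot\nu')$ with respect to the normalized volume of $M$. By (\ref{eq:closure}) the term $k_1t$ does not contribute to $\bar a$. Therefore
\[
4\av{f\bar a}=-4\mathcal K(f,1)=\mathcal K(f-1,f-1)-\mathcal K(f+1,f+1)\le K_n\av{|f-1|}^2.\qedhere
\]
\end{proof}

%==========================================
\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
%==========================================

\subsection{Overview and main ideas}

Let $\psi$ be the ground state. For each direction $\omega$ we cut it down to the function $\psi U(c)$ on $M_\omega$, using a profile $U$ with $U(0)=0$. The gradient of this function involves the curvature of $M$, and its energy can be bounded from below by the isoperimetric inequality of the flat shadow. For a suitable profile the bound is an equality on the round sphere, and the only global information it needs is the imbalance $a_\omega$. Averaging over $\omega$ then gives the desired inequality up to an error, which is quadratic in the deviation of $\psi^2$ from a constant.

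The norm $\|\cdot\|_\omega$ is smaller than the Riemannian norm, and so the average uses only $\frac9{11}$ of the kinetic energy of $\psi$. There is no such saving for curves, where the two norms agree. Theorem \ref{thm:H} will show that the remaining $\frac2{11}$ pay for the error.

Splitting the energy according to directions goes back to Linde's energy projections \cite{Li06,Li25}. Averaging over all directions, with the closure condition entering through a convolution, was done for curves by Suragan \cite{Su1}. Projections onto a plane were used for Sobolev inequalities on submanifolds by Castillon \cite{Ca}.

\subsection{An estimate for one direction}

\begin{lemma}[Hemisphere Lemma]\label{lem:hemi}
There are functions $U\in C^1[0,1]$ and $P\in C(0,1]$, depending only on $n$, such that $U(0)=0$, $PU^2$ is bounded,
\begin{equation}\label{eq:norm}
\int_0^1r^2U'^2\dd m=\int_0^1PU^2\dd m=\frac n2\,m_0,
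\end{equation}
and, for every $\omega\in S^n$ and every smooth $\psi>0$ on $M$,
\begin{equation}\label{eq:hemi}
\int_{M_\omega}\|\nabla(\psi U(c))\|_\omega^2\dd\sigma\ge\int_{M_\omega}\psi^2\left(P(c)U(c)^2-a_\omega C_q\,c^q\right)\mathrm d\sigma.
\end{equation}
\end{lemma}

The proof is postponed to Section \ref{sec:hemi}.

\subsection{Proof of Theorem \ref{thm:main}}

Round spheres give equality in (\ref{eq:main}). For $n\ge4$ the rest follows from $|A|^2\ge|H|^2/n$ and Theorem \ref{thm:H} with $\alpha=1/n$. So let $n\in\{2,3\}$, normalize $M$ as in Section \ref{sec:prelim}, and suppose that $\lambda_M\le n$. We have to show that $M$ is a unit sphere.

Let $\psi>0$ be the ground state with $\av{\psi^2}=1$, and put
\[
D:=\av{|\nabla\psi|^2},\qquad Q:=\av{|A|^2\psi^2},\qquad V:=\av{|\psi^2-1|}^2.
\]
Then $D+Q=\lambda_M\le n$.

\subsubsection*{Estimate 1 (based on the Hemisphere Lemma)}

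We integrate (\ref{eq:hemi}) over $\omega$ and exchange the order of integration. At a fixed point of $M$ write $\omega=c\nu+r\eta$ with a unit tangent vector $\eta$. Up to a constant factor, integrating over the directions with $c>0$ means averaging over $\eta$ and integrating against $\mathrm dm(c)$. With $A$ identified with the differential of $\nu$,
\[
\nabla(\psi U(c))=U\nabla\psi+r\psi U'A\eta.
\]
In the square of the norm $\|\cdot\|_\omega$ the mixed terms are odd in $\eta$ and drop out. Hence the average over $\eta$ is at most
\[
\frac{1+Nc^2}{n}\,U^2|\nabla\psi|^2+\frac{r^2U'^2}{n}\,|A|^2\psi^2.
\]
On the right side of (\ref{eq:hemi}) the same integration gives $\psi^2(\frac n2m_0-m_0\bar a)$. Divide by $m_0/2$ and use (\ref{eq:norm}), Lemma \ref{lem:barta} and Lemma \ref{lem:kernel}. The result is
\begin{equation}\label{eq:est1}
\tfrac9{11}D+Q\ge n-2\av{\psi^2\bar a}\ge n-\tfrac12K_nV.
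\end{equation}

\subsubsection*{Estimate 2 (based on Theorem \ref{thm:H})}

Take $F=\psi^{2/n}$ and $u=\psi^{1+1/n}$ in (\ref{eq:weighted}). Since $|H|^2\le n|A|^2$ and $Q\le n-D$,
\[
n^2\left(\av{\psi^{2+4/n}}-1\right)\le\left(4(1+\tfrac1n)^2-n\right)D.
\]
For $n=2$ the Cauchy--Schwarz inequality gives $V\le\av{\psi^4}-1$. For $n=3$ Pinsker's inequality gives $V\le2\av{\psi^2\log\psi^2}\le3(\av{\psi^{10/3}}-1)$. Therefore
\begin{equation}\label{eq:est2}
V\le\tfrac74D\quad(n=2),\qquad V\le\tfrac{37}{27}D\quad(n=3).
\end{equation}

\subsubsection*{Combining the two estimates}

By (\ref{eq:est2}), the error $\frac12K_nV$ is at most $\frac{49}{304}D$ for $n=2$ and at most $\frac{37}{216}D$ for $n=3$. Both fractions are below $0.172$. So (\ref{eq:est1}) gives
\[
n\ge D+Q\ge n+\left(\tfrac2{11}-0.172\right)D.
\]
As $\frac2{11}>0.18$, it follows that $D=0$ and $\lambda_M=n$. Then $\psi$ is constant, and the eigenvalue equation says that $|A|^2\equiv n$. In particular $|H|\le n$, so equality holds in (\ref{eq:alpha}). By Theorem \ref{thm:H}, $M$ is a round sphere. \qed

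%==========================================
\section{Proof of Theorem \ref{thm:H}}\label{sec:proofH}
%==========================================

\subsection{Overview and main ideas}

We use the Alexandrov--Bakelman--Pucci method in the form developed by Brendle for submanifolds \cite{Br1,Br2}. A map from the normal bundle onto $\R^{n+k}$ turns the integral of a weight over $\R^{n+k}$ into an integral over $M$. Our weight is a power of $1+|y|^2$; weights of this kind occur in \cite{BKM}. For one particular power the integral over each normal space can be computed exactly, including the dependence on $H$.

\subsection{The integral over a fibre}

\begin{lemma}\label{lem:fibre}
Let $S,F>0$, $h\ge0$ and $2a=SF-h^2/F$. Then
\[
\int_\R\frac{(a+hz)_+^n}{(S+z^2)^{n+1/2}}\dd z=I_nF^n,\qquad I_n:=2^{-n}\int_\R\frac{\mathrm dt}{(1+t^2)^{n+1/2}}.
\]
\end{lemma}

\begin{proof}
Put $\beta=h/F$, $v=z-\beta$ and $s=2(a+hz)/F$. Then $S+z^2=s+v^2$ and $s=S+\beta^2+2\beta v$. The substitution $t=v/\sqrt s$ maps $\{s>0\}$ bijectively onto $\R$, with
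\[
\sqrt s=\beta t+\sqrt{\beta^2t^2+S+\beta^2},\qquad
\frac{\mathrm dv}{\sqrt s}=\Big(1+\frac{\beta t}{\sqrt{\beta^2t^2+S+\beta^2}}\Big)\mathrm dt.
\]
The integrand becomes $(F/2)^n(1+t^2)^{-n-1/2}\dd v/\sqrt s$, and the part that is odd in $t$ integrates to zero.
\end{proof}

Taking $S=F=h=1$ and using polar coordinates, we find in particular
\begin{equation}\label{eq:total}
\int_{\R^{n+1}}(1+|y|^2)^{-n-1/2}\dd y=I_n|S^n|.
\end{equation}

\subsection{The covering argument}

The left side of (\ref{eq:weighted}) is positive, since a closed submanifold is not minimal. Both sides are homogeneous of degree $-1$ in $F$. After multiplying $F$ by a constant we may assume that the left side equals $n^2\int Fu^2$, and we have to prove $\int F^n\ge|S^n|$.

By this normalization, and because $M$ is connected, the equation
\[
2n\operatorname{div}(u^2\nabla\varphi)=n^2Fu^2-\frac{4|\nabla u|^2+|H|^2u^2}{F}
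\]
has a smooth solution $\varphi$. With $h=|H|/n$ and $S=1+|\nabla\varphi|^2$ it satisfies
\begin{equation}\label{eq:riccati}
\frac2n\Delta\varphi=SF-\frac{h^2}F-\frac1F\left|F\nabla\varphi+\frac{2\nabla u}{nu}\right|^2\le SF-\frac{h^2}F.
\end{equation}

Let $X$ be the immersion and let $y\in\R^{n+k}$. At a minimum point of $\varphi-X\cdot y$ we have $y=\nabla\varphi+\xi$ with a normal vector $\xi$, and the tensor $T:=\nabla^2\varphi-A\cdot\xi$ is nonnegative. So the map $\xi\mapsto\nabla\varphi+\xi$ sends the part $\{T\ge0\}$ of the normal bundle onto $\R^{n+k}$. Its Jacobian is $\det T$, and on that part
\begin{equation}\label{eq:amgm}
0\le\det T\le\left(\frac{\operatorname{tr}T}n\right)^n=\left(\frac{\Delta\varphi-H\cdot\xi}{n}\right)^n.
\end{equation}
The area formula gives
\[
\int_{\R^{n+k}}\frac{\mathrm dy}{(1+|y|^2)^{n+k/2}}\le\int_M\int_{\xi\perp TM}\frac{n^{-n}(\Delta\varphi-H\cdot\xi)_+^n}{(S+|\xi|^2)^{n+k/2}}\dd\xi.
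\]
Integrate out $k-1$ variables on each side, choosing them orthogonal to $H$ on the right. This produces the same constant on both sides and lowers the exponent to $n+\frac12$. By (\ref{eq:total}), (\ref{eq:riccati}) and Lemma \ref{lem:fibre} we arrive at $I_n|S^n|\le I_n\int F^n$. This proves (\ref{eq:weighted}).

Suppose that equality holds. Then (\ref{eq:riccati}) is an equality, so the open set $\{\operatorname{tr}T>0\}$ meets every normal space. On this set $T\ge0$ and the upper bound in (\ref{eq:amgm}) is attained, first almost everywhere and then everywhere by continuity. Thus $T$ is a multiple of the metric there. Varying $\xi$ shows that $M$ is totally umbilic. Being closed, connected and of dimension at least two, it is a round sphere.

Finally, let $F=1$ and let $u$ be the ground state of $-\Delta+\alpha|H|^2$. Since $|\nabla u|^2\ge4\alpha|\nabla u|^2$ for $\alpha\le\frac14$, we obtain (\ref{eq:alpha}) together with its equality case. \qed

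%==========================================
\section{Proof of Lemma \ref{lem:hemi}}\label{sec:hemi}
%==========================================

\subsection{Overview and main ideas}

The proof has four steps.
\begin{enumerate}
\item Construct $U$ from a nonlinear equation, chosen to make the round hemisphere a critical point of (\ref{eq:hemi}).
\item Derive the bounds on $U$ that are needed later.
\item Match the level sets of $\psi U(c)$ with the parallels of the round hemisphere and apply Lemma \ref{lem:iso}. This is a level set version of the transport argument of Cordero-Erausquin, Nazaret and Villani \cite{CNV}.
\item Show that the resulting integrand dominates the right side of (\ref{eq:hemi}) pointwise, up to a term with integral zero.
\end{enumerate}
The two dimensions are treated together, with the data in Table \ref{tab}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
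\begin{tabular}{lcc}
\toprule
 & $n=2$ & $n=3$\\
\midrule
$q,\ C_q$ & $\frac{11}4,\ \frac{15}4$ & $3,\ \frac{15\pi}8$\\
$\gamma_-(c)$ & $\frac7{20}c\,(\frac23-\log c)$ & $\frac7{10}c\,(\frac23-\log c)$\\
$\gamma_+(c)$ & $\frac38$ & $\frac58-\frac1{40}c^3$\\
$\vartheta_+(c)$ & $1+\frac3{64}c^2$ & $1+\frac1{30}c^2(4-c)$\\
$w_+=\max c\gamma_+(c)$ & $\frac38$ & $\frac35$\\
$\varepsilon$ & $0.113$ & $0.218$\\
$[\Lambda_-,\Lambda_+]$ & $[0,\ 0.5]$ & $[-0.261,\ 0.7]$\\
$\kappa_+$ & $\frac13$ & $\frac29$\\
$\beta_1,\ \beta_2,\ \beta_3$ & $1.56,\ 1.2,\ 4.42$ & $1.94,\ 1.08,\ 4.58$\\
\bottomrule
\end{tabular}
\caption{Comparison functions and constants.}\label{tab}
\end{table}

\subsection{Constructing $U$}

To a function of the form $U(c)=c\exp\int_0^c\gamma$, with $\gamma$ bounded, we attach
\[
g:=\frac{U'}U=\frac1c+\gamma,\qquad w:=c\gamma,\qquad P:=-\frac{\Delta_0U}{U},\qquad\vartheta:=\frac c{U^2}\int_0^cU'^2.
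\]
Differentiation gives
\begin{align}
cP'&=\mathcal N[\gamma]:=-cr^2\gamma''+\big((n+4)c^2-2\big)\gamma'+\Big(\frac2c+(n+2)c\Big)\gamma\nonumber\\
&\hspace{2.2cm}+2c^2\gamma^2-2cr^2\gamma\gamma',\label{eq:N}\\
c\vartheta'&=w^2-(1+2w)(\vartheta-1).\label{eq:theta}
\end{align}
We use two comparison principles. First, put $Lf:=cf'+(1+2w)f$. Since $(fU^2/c)'=(U/c)^2Lf$,
\begin{equation}\label{eq:L}
f\text{ bounded and }Lf\ge0\quad\Longrightarrow\quad f\ge0.
\end{equation}
Second, for two profiles the Wronskian $W=r^nU_1U_2(g_1-g_2)$ satisfies
\begin{equation}\label{eq:W}
W(0)=W(1)=0,\qquad W'=-r^{n-2}U_1U_2(P_1-P_2).
\end{equation}
If $P_1-P_2$ is nondecreasing, then $W$ first rises and then falls, so $g_1\ge g_2$.

\begin{lemma}\label{lem:U}
There is a profile $U\in C^1[0,1]\cap C^\infty(0,1]$ of the above form with
\begin{equation}\label{eq:U}
cP'=2N\vartheta,\qquad\gamma_-\le\gamma\le\gamma_+,\qquad1\le\vartheta\le\vartheta_+.
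\end{equation}
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{eq:barrier}
\mathcal N[\gamma_-]\le2N,\qquad\mathcal N[\gamma_+]\ge2N\vartheta_+.
\end{equation}
The linear part of $\mathcal N[\gamma_-]$ is $\frac7{20}N\big(3+\frac{n-3}3c^2-(2n+6)c^2\log c\big)$. For $n=3$ we have $0\le\gamma_-\le0.5016$, $-\gamma_-'\le\frac7{30}$ and $cr^2\le0.385$. Hence
\[
\mathcal N[\gamma_-]\le2.1+c^2(0.504-8.4\log c)+0.091\le2.191+4.2\,e^{-0.88}<4.
\]
For $n=2$ each term is at most half of its bound here. The second inequality in (\ref{eq:barrier}) follows for $n=2$ from $\frac38(\frac2c+4c)\ge\frac32\sqrt2>2$. For $n=3$ we drop the last term of (\ref{eq:N}), which is nonnegative, and use $\gamma_+\ge\frac35$ in the term before it. What remains is the elementary inequality
\[
\frac5{4c}+\frac{25}8c+\frac{131}{300}c^2+\frac2{15}c^3-\frac45c^4\ge4\qquad(0<c\le1).
\]
The minimum of its left side is $4.03\ldots$, attained near $c=0.65$.

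Let $\mathcal C$ be the closed convex set of all $\theta\in C[0,1]$ with $1\le\theta\le\vartheta_+$. Given $\theta\in\mathcal C$, let $U$ be the Dirichlet ground state on the round hemisphere for the potential $2N\int_c^1\theta(s)\dd s/s$. It is positive and depends only on $c$. The potential has only a logarithmic singularity, so $U\in C^1[0,1]$, we can normalize by $U'(0)=1$, and $U''=O(c|\log c|)$ near zero. Thus $U$ has the required form, and $cP'=2N\theta$. By (\ref{eq:barrier}) and (\ref{eq:W}), $\gamma_-\le\gamma\le\gamma_+$.

The function $\vartheta$ attached to this $U$ lies in $\mathcal C$ again. Indeed, (\ref{eq:theta}) reads $L(\vartheta-1)=w^2$, so by (\ref{eq:L}) it suffices to show $L(\vartheta_+-1)-w^2\ge0$. This expression is concave in $w$, and $0\le w\le c\gamma_+(0)$. It is nonnegative at $w=0$. At $w=c\gamma_+(0)$ it equals $\frac9{256}c^3$ for $n=2$ and $c^2(\frac3{320}+\frac c{30}-\frac{c^2}{24})$ for $n=3$, and both are nonnegative.

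By (\ref{eq:theta}), the functions $\vartheta$ obtained in this way are uniformly Lipschitz. If $\theta$ converges uniformly within $\mathcal C$, then the differences of the potentials tend to zero uniformly, and the ground states converge. So $\theta\mapsto\vartheta$ is a continuous compact map of $\mathcal C$ into itself, and Schauder's theorem gives a fixed point. Smoothness on $(0,1]$ follows by iterating
\begin{equation}\label{eq:flux}
r^nU'(c)=\int_c^1PU\dd m.\qedhere
\end{equation}
\end{proof}

\subsection{Properties of $U$}

From now on $U$ is the profile of Lemma \ref{lem:U}. In particular $0\le w\le w_+$. Put
\[
\zeta(c):=\frac{C_q\,c^q}{2U(c)^2},\qquad\kappa:=\frac1{2U(1)^2\vartheta(1)}.
\]

\begin{lemma}\label{lem:prop}
The identities (\ref{eq:norm}) hold, and
\begin{enumerate}
\item[(a)] $r^2g^2+P-2N\vartheta=U^{-2}$ and $\int_0^12U^2\vartheta\dd m=\int_0^12U^2\zeta\dd m=m_0$,
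\item[(b)] $(1/g)'\ge\frac5{13}$,
\item[(c)] $0\le c\vartheta'\le\varepsilon$,
\item[(d)] $\Lambda_-\le c\zeta'\le\Lambda_+$ and $\kappa\le\kappa_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (\ref{eq:U}), the function $r^2U'^2+PU^2-2Nc\int_0^cU'^2$ has derivative zero. It equals $1$ at $c=0$, which gives the first identity. Integration by parts shows that the two integrals in (\ref{eq:norm}) have a common value $I$, and that $\int2U^2\vartheta\dd m=2I/n$. Integrating the first identity against $U^2\dd m$ gives $2I-2NI/n=m_0$, so $I=\frac n2m_0$. The integral involving $\zeta$ is $m_0$ by the choice of $C_q$.

(b) We first note that $U$ is convex, that is, $ncU'\ge PU$. This is clear where $P\le0$. If $P(c)>0$, then $P(s)U(s)/s$ increases on $[c,1]$, and the claim follows from (\ref{eq:flux}). Next, $\gamma\le\frac58$ gives
\[
r^2U'^2\le(1-c^2)(1+\tfrac58c)^2e^{5c/4}<\tfrac{13}5;
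\]
the middle expression is log-concave, with maximum $2.57\ldots$ near $c=0.64$.

Put $\Psi=(1/g)'$. Differentiating $r^2(g'+g^2)-ncg+P=0$ and using (a), we find
\[
-(r^{n+2}U'^2\Psi)'=2cr^nU'^2+\frac{r^n}c\left(1-r^2U'^2\Psi\right).
\]
Suppose that $\Psi(c)<\frac5{13}$ at some $c<1$, and let $c_1\le1$ be maximal such that $\Psi<\frac5{13}$ on $[c,c_1)$. The last term above is positive on this interval. Either $\Psi(c_1)=\frac5{13}$ or $r_1:=\sqrt{1-c_1^2}$ vanishes. Since $U'$ increases, integration gives
\[
r^{n+2}\Psi(c)\ge\tfrac5{13}r_1^{n+2}+\tfrac2{n+2}(r^{n+2}-r_1^{n+2})\ge\tfrac5{13}r^{n+2},
\]
a contradiction.

(c) We show first that $w$ is nondecreasing. Formula (\ref{eq:W}) also holds for $U_1=U$ and $U_2=c^\mu$ with $\mu>1$. Then $W$ has the sign of $1+w-\mu$, and
\[
c^3(P_1-P_2)'=2Nc^2\vartheta-2\mu(\mu-1).
\]
The function $c^2\vartheta$ increases, because $c\vartheta'\ge-0.22$ by (\ref{eq:theta}) and (\ref{eq:U}). So the set where $P_1<P_2$ is an interval. Hence $W$ falls, rises and falls again, where some of these phases may be absent. As $W$ vanishes at both ends, it cannot pass from positive to negative values. This holds for every $\mu>1$, so $w'\ge0$.

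Convexity gives $\int_0^cU'^2\le UU'$, that is, $\vartheta\le1+w$. Differentiating (\ref{eq:theta}) yields $L(c\vartheta')=2cw'(1+w-\vartheta)\ge0$, and so $\vartheta'\ge0$.

For the upper bound, (b) gives $cw'=(1+w)-\Psi(1+w)^2\le\frac{13}{20}$. Since $w\le\frac35$,
\[
L\left(\vartheta-1-\tfrac3{10}w^3\right)=w^2\left(1-\tfrac3{10}\big(3cw'+w(1+2w)\big)\right)\ge0.
\]
Thus $\vartheta-1\ge\frac3{10}w^3$, and (\ref{eq:theta}) gives $c\vartheta'\le w^2-\frac3{10}w^3(1+2w)$. The right side increases on $[0,\frac35]$ and is less than $\varepsilon$ at $w=w_+$.

(d) We have $U^2\ge c^2e^{G}$ with $G:=2\int_0^c\gamma_-=\frac7{20}Nc^2(\frac76-\log c)$. Hence $\kappa\le\frac12e^{-49N/120}\le\kappa_+$ and
\[
\zeta\le\zeta_+:=\tfrac12C_q\,c^{q-2}e^{-G}.
\]
The function $w_-:=c\gamma_-$ increases, and $q-2-2w_->0$ on $[0,1]$. In particular $\zeta_+$ increases. Now
\[
c\zeta'=(q-2-2w)\zeta.
\]
This is nonnegative for $n=2$, and at least $-\frac15\zeta_+(1)=-0.2603\ldots$ for $n=3$.

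From above, $c\zeta'$ is bounded by the explicit function $(q-2-2w_-)\zeta_+$. Its derivative has the sign of $(q-2-2w_-)^2-2cw_-'$, which decreases on $(0,e^{-1/3}]$ and is negative on $[e^{-1/3},1]$. So there is a single maximum. It is $0.486\ldots$, near $c=0.47$, for $n=2$, and $0.60\ldots$, near $c=0.38$, for $n=3$.
\end{proof}

\subsection{Matching the level sets}

Fix $\omega$ and write $a=a_\omega$. All integrals with respect to $\sigma$ are over $M_\omega$ unless indicated otherwise, and $\sigma(M_\omega)=(1+a)m_0$. With $u=\psi U(c)$, inequality (\ref{eq:hemi}) becomes
\begin{equation}\label{eq:goal}
\int\|\nabla u\|_\omega^2\dd\sigma\ge\int u^2\big(P(c)-2a\zeta(c)\big)\dd\sigma.
\end{equation}
It is homogeneous in $\psi$, so we may assume that $\int u^2\dd\sigma=e^{a/N}\int_0^1U^2\dd m$.

For $s>0$ define $b_s\in[0,1]$ by
\[
\int_{\{u>s\}}u^2\dd\sigma=e^{a/N}\int_{b_s}^1U^2\dd m.
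\]
Define a function $b$ on $M_\omega$ by $b=b_s$ on each level set $\{u=s\}$ of measure zero. On each of the at most countably many other level sets, spread the values of $b$ over the corresponding jump of $s\mapsto b_s$. Since $\sigma$ has no atoms, this can be done so that
\begin{equation}\label{eq:push}
\int u^2f(b)\dd\sigma=e^{a/N}\int_0^1U^2f\dd m\qquad\text{for all Borel functions }f\ge0.
\end{equation}
Put $J:=e^{-a/N}u^2/U(b)^2$. For all but countably many $s$, (\ref{eq:push}) gives
\[
n\int_{\{u>s\}}bJ\dd\sigma=n\int_{b_s}^1c\dd m=(1-b_s^2)^{n/2}.
\]
By H\"older's inequality,
\[
\sqrt{1-b_s^2}\,\Big(n\int_{\{u>s\}}c\dd\sigma\Big)^{N/n}\ge n\int_{\{u>s\}}(c^NbJ)^{1/n}\dd\sigma.
\]
Let $\Omega\in C^1[0,\infty)$ be increasing with $\Omega(0)=0$. Apply Lemma \ref{lem:iso} with $\chi(s)=\Omega'(s)\sqrt{1-b_s^2}$, and use $\|\nabla u\|_\omega^2\ge\chi(u)\|\nabla u\|_\omega-\frac14\Omega'(u)^2(1-b^2)$. The latter holds almost everywhere, because $\nabla u=0$ almost everywhere on the exceptional level sets. We obtain
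\begin{equation}\label{eq:transport}
\int\|\nabla u\|_\omega^2\dd\sigma\ge\int\left(n\,\Omega(u)(c^NbJ)^{1/n}-\tfrac14\Omega'(u)^2(1-b^2)\right)\mathrm d\sigma.
\end{equation}

To choose $\Omega$, write $u=e^\ell U(t)$, where $\ell=0$ and $t\in(0,1]$ if $u\le U(1)$, and where $t=1$ and $\ell>0$ otherwise. Put
\[
\Omega(u):=2e^{\tau\ell}\int_0^tU'^2=\frac{2u^2\vartheta(t)}t\,e^{(\tau-2)\ell},\qquad\tau:=\frac{g(1)}{\vartheta(1)}.
\]
Then $\Omega'(u)=2U'(t)e^{(\tau-1)\ell}\le2g(t)u$, since $\tau\le1+w_+<2$. Moreover $P(1)=ng(1)$, so Lemma \ref{lem:prop}(a) at $c=1$ gives $n\tau-2N=2\kappa$.

Introduce
\[
x:=\log\frac ct,\qquad z:=\log\frac bt,\qquad\delta:=2\log\frac{U(b)}{U(t)}-z=\int_t^b(1+2w(s))\frac{\mathrm ds}s,
\]
and define $y$ by
\begin{equation}\label{eq:y}
ny=Nx-\delta-\frac aN+2\kappa\ell.
\end{equation}
In these variables (\ref{eq:transport}) implies
\begin{equation}\label{eq:Y}
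\int\|\nabla u\|_\omega^2\dd\sigma\ge\int2u^2\,Y\dd\sigma,\qquad Y:=n\vartheta(t)e^y-\tfrac12g(t)^2(1-b^2).
\end{equation}

\subsection{The pointwise estimate}

\subsubsection*{Splitting the integrand}

Put $B(s):=e^s-1-s$ and
\begin{align*}
Z&:=\tfrac12g(t)^2(b^2-t^2)-\vartheta(t)\delta-\vartheta(b)+\vartheta(t),\\
E&:=N\int_0^x\big(\vartheta(te^s)-\vartheta(t)\big)\dd s=\tfrac12P(c)-\tfrac12P(t)-N\vartheta(t)x,\\
j(a)&:=1+a-\frac aN-(1+a)e^{-a/N}.
\end{align*}
Write $e^y=1+y+B(y)$ in $Y$, insert (\ref{eq:y}), and use Lemma \ref{lem:prop}(a) at the point $t$. Since $\frac12U(t)^{-2}=\frac12u^{-2}+\kappa\vartheta(t)(1-e^{-2\ell})$, this gives
\[
Y=\tfrac12P(c)-E+Z+\vartheta(t)\big(nB(y)+\kappa B(-2\ell)\big)+\vartheta(b)-\frac aN\vartheta(t)-\frac1{2u^2}.
\]
We regroup the terms as $Y=\frac12P(c)-a\zeta(c)+R_0+R$, where
\begin{align*}
R_0&:=\big((1+a)e^{-a/N}-a\big)\vartheta(b)+a\zeta(b)-\frac1{2u^2},\\
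R&:=\vartheta(t)\big(nB(y)+\kappa B(-2\ell)\big)+Z+j(a)\vartheta(b)\\
&\qquad-E+\frac aN\big(\vartheta(b)-\vartheta(t)\big)+a\big(\zeta(c)-\zeta(b)\big).
\end{align*}
By (\ref{eq:push}) and Lemma \ref{lem:prop}(a),
\[
\int2u^2R_0\dd\sigma=(1+a)m_0-\sigma(M_\omega)=0.
\]
So (\ref{eq:goal}) follows from (\ref{eq:Y}) once we have shown that $R\ge0$.

\subsubsection*{The positive terms}

Regard $Z$ as a function of $\delta$ for fixed $t$. It vanishes at $\delta=0$, and by (\ref{eq:theta}), with $w=w(b)$,
\[
\frac{\mathrm dZ}{\mathrm d\delta}=\frac{(1+w)^2}{1+2w}\left(\frac{g(t)^2}{g(b)^2}-1\right)+\vartheta(b)-\vartheta(t).
\]
Lemma \ref{lem:prop}(b) and $w\le\frac35$ give
\[
\frac{\mathrm d}{\mathrm d\delta}\log\frac{g(t)^2}{g(b)^2}\ge\frac{10}{13}\cdot\frac{1+w}{1+2w}\ge\frac59.
\]
Since $\vartheta$ is nondecreasing, $\mathrm dZ/\mathrm d\delta$ is at least $e^{5\delta/9}-1$ for $\delta>0$ and at most this value for $\delta<0$. Hence
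\begin{equation}\label{eq:Z}
Z\ge\tfrac95B\big(\tfrac59\delta\big).
\end{equation}
Further, $j(0)=j'(0)=0$, and $j''(a)=N^{-2}e^{-a/N}(2N-1-a)$ decreases on $[-1,1]$. Therefore
\begin{equation}\label{eq:j}
j(a)\ge j(1)a^2,\qquad j(1)>0.264\quad(n=2),\qquad j(1)>0.286\quad(n=3).
\end{equation}

\subsubsection*{The remaining terms}

Put $p:=\vartheta(c)-\vartheta(t)$, so that $|p|\le\vartheta_+(1)-1$. The function $\phi(s)=\vartheta(te^s)-\vartheta(t)$ is nondecreasing with $|\phi(s)|\le\varepsilon|s|$. Thus
\[
E=Npx-N\int_0^xs\,\phi'(s)\dd s\le Npx-\frac{Np^2}{2\varepsilon}.
\]
By Lemma \ref{lem:prop} and the mean value theorem,
\[
\zeta(c)-\zeta(b)=\Lambda(x-z),\qquad\vartheta(b)-\vartheta(t)=\varepsilon'z,\qquad z=\rho\,\delta,
\]
for some $\Lambda\in[\Lambda_-,\Lambda_+]$, $\varepsilon'\in[0,\varepsilon]$ and $\rho\in[(1+2w_+)^{-1},1]$. Set
\[
l_1:=-\frac\Lambda N,\qquad l_2:=l_1+\rho\Big(\Lambda-\frac{\varepsilon'}N\Big),\qquad p_i:=p+al_i.
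\]
After eliminating $x$ by (\ref{eq:y}), the second line of $R$ is at least
\[
\frac{Np^2}{2\varepsilon}-p_1\Big(ny-2\kappa\ell+\frac aN\Big)-p_2\,\delta.
\]

The point $(l_1,l_2)$ is affine in each of $\Lambda$, $\varepsilon'$ and $\rho$ separately. Inserting their extreme values shows that it lies in the quadrilateral with the vertices
\begin{equation}\label{eq:vertices}
\begin{aligned}
n=2:&\quad(0,0),\ (0,-0.28),\ (-0.5,-0.28),\ (-0.5,0),\\
n=3:&\quad(0.1305,0.012),\ (0.1305,-0.24),\ (-0.35,-0.09),\ (-0.35,0.35).
\end{aligned}
\end{equation}
In particular $|p_i|\le0.55$ for $n=2$ and $|p_i|\le0.45$ for $n=3$.

\subsubsection*{Reduction to a quadratic form}

Young's inequality states that $B(s)\ge vs-B^*(v)$ for $v>-1$, where $B^*(v)=(1+v)\log(1+v)-v$. Together with $\vartheta\ge1$, (\ref{eq:Z}) and (\ref{eq:j}), it gives
\[
R\ge j(1)a^2+\frac{Np^2}{2\varepsilon}-\frac{ap_1}N-(n+\kappa)B^*(p_1)-\tfrac95B^*(p_2).
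\]
The quotient $B^*(v)/v^2$ is decreasing. It is less than $\frac23$ at $v=-0.55$ and less than $\frac35$ at $v=-0.45$. With the constants $\beta_i$ of Table \ref{tab} we therefore have
\[
R\ge j(1)a^2+\beta_3p^2-\frac{ap_1}N-\beta_1p_1^2-\beta_2p_2^2.
\]
Since $\beta_3>\beta_1+\beta_2$, we can minimize over $p\in\R$. This yields $R\ge a^2\big(j(1)-\Phi(l_1,l_2)\big)$, where
\[
\Phi(l_1,l_2):=\frac{(N^{-1}+2\beta_1l_1+2\beta_2l_2)^2}{4(\beta_3-\beta_1-\beta_2)}+\beta_1l_1^2+\beta_2l_2^2+\frac{l_1}N.
\]
The function $\Phi$ is convex, so it is enough to evaluate it at the vertices (\ref{eq:vertices}). Rounded upwards, the values are
\begin{align*}
n=2:&\quad0.151,\quad0.111,\quad0.213,\quad-0.062,\\
n=3:&\quad0.270,\quad0.199,\quad0.249,\quad0.197.
\end{align*}
By (\ref{eq:j}), all of them are smaller than the corresponding $j(1)$. Hence $R\ge0$. This proves (\ref{eq:goal}) and with it Lemma \ref{lem:hemi}. \qed

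\end{document}
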